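\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\I}{\infty}
\newcommand{\LR}[1]{{\langle #1 \rangle}}
\newcommand{\dist}{\operatorname{dist}}
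\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Klein-Gordon-Zakharov with equal speeds]{Finite energy well-posedness without null structure, and global dynamics of the 3D Klein-Gordon-Zakharov system with equal speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 3D Klein-Gordon-Zakharov system with equal propagation speeds has no null structure, and it has been suspected to be ill-posed in the energy space. We prove that it is unconditionally well-posed there, and that so is every Lagrangian wave system with nonlinearity of the type $\Phi\p\Phi+\Phi^3$. Below the ground state energy we obtain the dichotomy between global existence and finite time blow up, without symmetry. The radial global solutions scatter. Without symmetry, the scattering data are nowhere dense, and every positive energy level below the ground state carries stable travelling waves.
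\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem for the 3D Klein-Gordon-Zakharov system
\EQ{\label{KGZ}
 \begin{cases}\ddot u-\De u+u=nu,\\ \ddot n/\al^2-\De n=-\De u^2,\end{cases}
 \qquad (u,n):\R^{1+3}\to\R\times\R,}
in the resonant case $\al=1$, where the two waves have the same speed. Except in the discussion of earlier work, $\al=1$ throughout. Put $D=\sqrt{-\De}$, $\LR D=\sqrt{1-\De}$ and $\Box=\p_t^2-\De$. The state $X=(u,\dot u,n,\dot n)$ is taken in the energy space $\cH=H^1\times L^2\times L^2\times\dot H^{-1}$, with
\[
 \|X\|^2=\|u\|_{H^1}^2+\|\dot u\|_2^2+\tfrac12\|n\|_2^2+\tfrac12\|D^{-1}\dot n\|_2^2,
\]
and the conserved energy is
\EQ{
 E(X)=\tfrac12\|X\|^2-\tfrac12\Ga(X),\qquad \Ga(X)=\int_{\R^3}nu^2dx.}

The system models the coupling of Langmuir and ion sound waves. For $\al=1$, global solutions are known for small, smooth and decaying data \cite{OTT1,Ts,Do,CX}. The finite energy theory has needed different speeds. Ozawa, Tsutaya and Tsutsumi \cite{OTT2} proved well-posedness in $\cH$ for $\al<1$; see also \cite{MN,Pe}. For $\al\ne1$ and radial data, Guo, Nakanishi and Wang proved small energy scattering \cite{GNW1}, and then the dichotomy between scattering and blow up below the ground state \cite{GNW2}. For recent progress on the companion Zakharov system, see \cite{CN,GN,Liu}.

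There is a good reason for excluding $\al=1$. In that case \eqref{KGZ} has the form $\Box\Phi=\Phi\p\Phi+\cdots$. Such equations are well-posed in $H^s\times H^{s-1}$ for $s>1$ by the method of Ponce and Sideris \cite{PS}, but Lindblad \cite{L} showed that $\Box\Phi=\Phi(\p_t-\p_1)\Phi$ is ill-posed for $s=1$. Klainerman and Machedon \cite{KM1,KM2} reached $s=1$ for the Maxwell-Klein-Gordon and Yang-Mills equations by means of their null structure. The system \eqref{KGZ} has none, and it was suggested in \cite[Section 1]{GNW2} that it may be locally ill-posed in $\cH$ when $\al=1$. To our knowledge, even the global regularity of smooth solutions with small energy has been open.

We show that the system is in fact well-posed. By a \emph{weak solution} on an interval $I$ we mean a distributional solution with $X\in L^\I(I;\cH)$. We always take its weakly continuous representative.

\begin{thm}\label{thm:wp}
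For each $M>0$ there is $T>0$ such that for every $X_0\in\cH$ with $\|X_0\|\le M$, \eqref{KGZ} has a solution $X\in C([-T,T];\cH)$ with $X(0)=X_0$. It is unique among weak solutions, it conserves $E$, and the map $X_0\mapsto X\in C([-T,T];\cH)$ is continuous. If $\LR D^sX_0\in\cH$ for some $s\ge1$, then $\LR D^sX(t)$ is continuous in $\cH$ as long as the solution exists.

However small $M$ and $T$ are, the map $X_0\mapsto X$ is not uniformly continuous.
\end{thm}

The last statement shows that the solution cannot be obtained by the usual contraction argument.

Next we turn to the global dynamics. Let $Q$ be the ground state, that is the positive radial $H^1$ solution of $-\De Q+Q=Q^3$, and let
\[
 J(u)=\tfrac12\|u\|_{H^1}^2-\tfrac14\|u\|_4^4,\qquad K_0(u)=\|u\|_{H^1}^2-\|u\|_4^4,\qquad J_0=J(Q).
\]
The region below the static solution $(u,n)=(Q,Q^2)$ is divided into
\[
 \K^+=\{E(X)<J_0,\ K_0(u)\ge0\},\qquad \K^-=\{E(X)<J_0,\ K_0(u)<0\}.
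\]
Let $S(t)$ be the unitary group on $\cH$ generated by the linear part of \eqref{KGZ}. A solution \emph{scatters} as $t\to\pm\I$ if $S(-t)X(t)$ converges in $\cH$.

\begin{thm}\label{thm:dich}
(a) If $X_0\in\K^+$, then the solution is global and $\|X(t)\|^2\le6E(X_0)$. If in addition $X_0$ is radial, then the solution scatters in both time directions.

(b) If $X_0\in\K^-$, then the solution blows up in finite time in both directions.
\end{thm}

Thus the dichotomy of \cite{GNW2} holds for every $\al>0$. The threshold $J_0$ is optimal because of $(Q,Q^2)$. At $\al=1$, the radial assumption for scattering is essential, in a strong sense.

\begin{thm}\label{thm:nonrad}
(a) The data in $\K^+$ whose solutions scatter as $t\to\I$ form a nowhere dense subset of the open set $\K^+$.

(b) For each $E_0\in(0,J_0)$ there is a nonempty set $\cG\subset\K^+\cap\{E=E_0\}$, compact modulo translations, such that each $X\in\cG$ generates a travelling wave $X(x-cte_1)$ with some $0<c<1$. The set $\cG$ is stable: for every $\e>0$ there is $\de>0$ such that $\dist(X(0),\cG)<\de$ implies $\dist(X(t),\cG)<\e$ for all $t\in\R$.
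\end{thm}

The well-posedness is a case of a general fact: in three dimensions, a conserved energy can replace the null structure. Consider
\EQ{\label{gen}
 \Box\Phi=\sum_{\mu=0}^3b^\mu(\Phi)\p_\mu\Phi+c(\Phi),\qquad\Phi:\R^{1+3}\to\R^d,}
where the $b^\mu$ are arbitrary affine matrix valued functions, and $c$ is a polynomial map of degree at most $3$ with $c(0)=0$. Weak solutions are now those with $(\Phi,\dot\Phi)\in L^\I(I;H^1\times L^2)$.

\begin{thm}\label{thm:gen}
(a) Weak solutions of \eqref{gen} are determined by their data. If the data of a weak solution on $I$ are in $H^{s+1}\times H^s$ with $s\ge1$, then $(\Phi,\dot\Phi)\in C(I;H^{s+1}\times H^s)$.

(b) Suppose that the $H^\I$ solutions of \eqref{gen} conserve
\EQ{\label{genE}
 \cE=\int_{\R^3}\frac{|\dot\Phi|^2+|\na\Phi|^2}2+\sum_{j=1}^3a^j(\Phi)\cdot\p_j\Phi+\cV(\Phi)\,dx,}
where $a^j$ and $\cV$ are polynomials of degree at most $2$ and $4$ respectively, and $a^j,\cV,\cV'$ vanish at $0$. Then for all data in $H^1\times L^2$ there is a solution in $C([-T,T];H^1\times L^2)$, with $T$ depending only on the norm of the data. It conserves $\cE$ and depends continuously on the data. If $\cV(\Phi)\ge\sum_j|a^j(\Phi)|^2-C|\Phi|^2$, then all solutions are global.
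\end{thm}

\begin{rem}
Part (b) applies to every Lagrangian
\[
 \tfrac12(|\dot\Phi|^2-|\na\Phi|^2)-\textstyle\sum_{\mu=0}^3a^\mu(\Phi)\cdot\p_\mu\Phi-\cV(\Phi)
\]
with $a^\mu,\cV$ as above. Neither gauge nor Lorentz invariance is needed. It also gives large data global well-posedness and regularity for non-Lagrangian systems such as $\Box\Phi=\Phi\times\dot\Phi$. By Lindblad's example, the conservation law cannot be dropped.
\end{rem}

Let us describe the proofs. On a time interval of length $T$, each dyadic piece of the undifferentiated factor in $\Phi\p\Phi$ perturbs the free flow by $T^{1/2}$ times its $H^1$ norm. Hence $K$ pieces contribute $(TK)^{1/2}$ times the energy norm. The main step, Lemma \ref{lem:short}, shows that for \emph{any} weak solution the frequencies below $2^K$ obey the estimates of free waves on intervals of length $\sim1/K$. This is just enough for uniqueness and regularity, since $\sum1/K=\I$. The way of concluding from such a logarithmic bound goes back to Yudovich \cite{Y} and Brezis and Gallouet \cite{BG}. Time intervals depending on the frequency were used in \cite{BGT,KTz,IKT}, and the bilinear estimates we need are classical \cite{KT,FK}. For earlier results on unconditional uniqueness for wave systems, see \cite{Z,MN}.

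The radial scattering does not use normal forms or concentration compactness. In the spirit of Dodson and Murphy \cite{DM} it starts from a virial estimate, which here is global in time. We combine it with a bound on light cones. The blow up follows the concavity argument of \cite{OT,GNW2}. Theorem \ref{thm:nonrad} comes from the existence of arbitrarily small states whose momentum exceeds their energy. Small travelling waves are known to obstruct scattering for half-wave equations \cite{BGLV}, and the stability argument is that of Cazenave and Lions \cite{CL}.

\section{Hamiltonian and variational structures}

\subsection{Conservation laws}
Let $\phi=D^{-2}\dot n\in\dot H^1$. The second equation of \eqref{KGZ} becomes
\EQ{\label{nphi}
 \dot n=-\De\phi,\qquad\dot\phi=u^2-n,}
so that $(u,\phi)$ solves the local system
\[
 \Box u+u=u^3-u\dot\phi,\qquad\Box\phi=2u\dot u.
\]
We call a solution \emph{regular} if $u,\dot u,\phi,\dot\phi\in C_0^\I$ at $t=0$. Such data are dense in $\cH$, and the radial ones are dense in the radial subspace. By Theorem \ref{thm:wp} and the finite speed of propagation, a regular solution is smooth and supported in $|x|\le C+|t|$. It satisfies
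\EQ{\label{locE}
 &\p_t{\bf e}=\na\cdot(\dot u\na u+\tfrac12\dot\phi\na\phi),\\
 &{\bf e}:=\tfrac12(\dot u^2+|\na u|^2+u^2)-\tfrac14u^4+\tfrac14(\dot\phi^2+|\na\phi|^2),}
and $E=\int{\bf e}\,dx$. In particular $E(X)\ge J(u)$ on $\cH$. Integration by parts also shows the conservation of the momentum
\EQ{
 \cP(X)=\int_{\R^3}\big(\tfrac12n\p_1\phi-\dot u\p_1u\big)dx,}
which extends to all solutions by continuous dependence.

\subsection{Virial identity}
For a regular radial solution, let $r=|x|$ and $w=ru$, $m=rn$, $p=\p_r(r\phi)$. Then
\EQ{\label{1d}
 \ddot w-w_{rr}+w=nw,\qquad\dot m=-p_r,\qquad\dot p=-m_r+(w^2/r)_r.}
For $R\ge1$ put $\chi_R=e^{-r/R}$, $a(r)=\int_0^r\chi_R^2\le R/2$ and
\[
 \cM_R(t)=4\pi\int_0^\I\big[amp-\dot w(2aw_r+a'w)\big]dr,\qquad|\cM_R|\lec R\|X\|^2.
\]
Since $a(0)=w(t,0)=0$, we have
\begin{align*}
 -\frac d{dt}\int\dot w(2aw_r+a'w)dr&=\int\big[2a'w_r^2-\tfrac12a'''w^2-n(aw^2)_r\big]dr,\\
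 \frac d{dt}\int amp\,dr&=\int\big[\tfrac12a'(m^2+p^2)+an(w^2)_r-\tfrac arnw^2\big]dr.
\end{align*}
As in \cite{KMM}, we absorb the weight into the unknown. For our weight this produces no error:
\[
 \int\big[2a'w_r^2-\tfrac12a'''w^2\big]dr=2\int\chi_R^2(w_r^2-R^{-2}w^2)dr=2\int|(\chi_Rw)_r|^2dr.
\]
Dropping $p^2$ and going back to $\R^3$, we obtain
\EQ{\label{virial}
 &\cM_R'\ge\cD_R-\int_{\R^3}\Big(\chi_R^2+\frac ar\Big)nu^2dx,\\
 &\cD_R:=2\|\na(\chi_Ru)\|_2^2+\tfrac12\|\chi_Rn\|_2^2.}

\subsection{Variational estimates}
The Pohozaev identities give $\|Q\|_2^2=J_0$, $\|\na Q\|_2^2=3J_0$ and $\|Q\|_4^4=4J_0$. By \cite{W}, $Q$ maximizes $\|u\|_4^4/(\|u\|_2\|\na u\|_2^3)$. Hence, with the notation
\[
 \|u\|_2^2=J_0y_1,\qquad\|\na u\|_2^2=3J_0y_2,\qquad\|n\|_2^2=4J_0y_3,
\]
we have
\EQ{\label{GN}
 \|u\|_4^4\le4J_0y_1^{1/2}y_2^{3/2},\qquad|\Ga(X)|\le4J_0y_1^{1/4}y_2^{3/4}y_3^{1/2}.}
The inequality of arithmetic and geometric means yields $\|u\|_4^4\le\|u\|_{H^1}^4/(4J_0)$ and
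\EQ{\label{Gbd}
 |\Ga(X)|\le\tfrac23\|X\|^3/\sqrt{6J_0}.}
Therefore
\begin{align}
 \|u\|_{H^1}^2\le4J_0&\implies K_0(u)\ge0\ \text{ and }\ J(u)\ge\tfrac14\|u\|_{H^1}^2,\label{well1}\\
 \|X\|^2\le6J_0&\implies E(X)\ge\tfrac16\|X\|^2.\label{well2}
\end{align}

\begin{lem}\label{lem:var}
(a) $\K^+$ is the connected component of $0$ in the open set $\{E<J_0\}$, and $\K^+=\{E<J_0,\ \|X\|^2<6J_0\}$.

(b) Let $X\in\K^+$ and $E(X)\le\te J_0$ with $0<\te<1$. Put $\ka=(2\te/(1+\te))^{1/4}<1$. If $f\in H^1$ and $g\in L^2$ satisfy $\|f\|_2\le\|u\|_2$ and $\|g\|_2\le\|n\|_2$, then
\[
 2\int gf^2dx\le\ka\big(2\|\na f\|_2^2+\tfrac12\|g\|_2^2\big).
\]
\end{lem}

\begin{proof}
(a) By \eqref{well1} and $\|u\|_{H^1}^2=4J(u)-K_0(u)$, we have $\K^+=\{E<J_0,\ \|u\|_{H^1}^2<4J_0\}$. By \eqref{well1} and \eqref{well2}, neither $\|u\|_{H^1}^2=4J_0$ nor $\|X\|^2=6J_0$ is possible when $E<J_0$. So both $\K^+$ and $\{E<J_0,\ \|X\|^2<6J_0\}$ are open and closed in $\{E<J_0\}$. Both are path connected to $0$. In the first set, $E$ is nondecreasing along
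\[
 (\la u,\ \la\dot u,\ \la^2u^2+\la(n-u^2),\ \la\dot n),\qquad0\le\la\le1,
\]
by \eqref{locE} and \eqref{well1}. In the second, it is nondecreasing along $\la X$ by \eqref{Gbd}.

(b) Using \eqref{GN} and $4y_1^{1/4}y_2^{3/4}y_3^{1/2}\le y_1y_3^2+3y_2$, we get
\[
 y_1(1-y_3^2)+2y_3\le2E(X)/J_0<2.
\]
Thus $y_3\ne1$ on $\K^+$, and so $y_3<1$ by connectedness. The same inequality now gives $y_3\le\te$ and $y_1\le2/(1+y_3)$, whence $y_1y_3\le\ka^4$. Let $y_j'$ be the corresponding quantities for $(f,g)$. Then $y_1'y_3'\le\ka^4$, and \eqref{GN} gives
\[
 2\int gf^2dx\le8\ka J_0(y_2')^{3/4}(y_3')^{1/4}\le\ka J_0(6y_2'+2y_3').\qedhere
\]
\end{proof}

\section{Well-posedness without null structure}
In this section we prove Theorems \ref{thm:wp} and \ref{thm:gen}. It is independent of Section 2.

\subsection{The first order system}
By an operator of order zero we mean a map $U\mapsto a(\na)U+b(\na)\overline U$, where $a(\na)$ and $b(\na)$ are Fourier multipliers with bounded, possibly matrix valued, symbols. We consider
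\EQ{\label{abs}
 LU:=(\p_t-iD)U=F(U)=\cB(U,U)+\cR(U),\qquad U(t,x)\in\C^d,}
where $\cB(V,W)$ is a finite sum of terms $A_0[(\LR D^{-1}A_1V)(A_2W)]$, and $\cR(U)$ is a finite sum of terms $A_0U$ and $A_0\prod_{j=1}^3(\LR D^{-1}A_jU)$, with all $A_j$ of order zero.

The system \eqref{gen} takes this form for $U=\dot\Phi+i\LR D\Phi$, because $\LR D-D$ is of order zero. For \eqref{KGZ} we take
\[
 U=(\cU,\cN)=\big(\dot u+i\LR Du,\ (n-iD^{-1}\dot n)/\sqrt2\big),
\]
so that $\|U\|_2=\|X\|$ and
\EQ{\label{KGZ1}
 (\p_t-i\LR D)\cU=nu,\qquad(\p_t-iD)\cN=-iD(u^2)/\sqrt2.}
This has the form \eqref{abs}, as $D(u^2)=-2D^{-1}\na\cdot(u\na u)$. In both cases, weak solutions correspond to solutions $U\in L^\I(I;L^2)$.

Let $P_0$ be the Fourier projection to $|\xi|<1$, and $P_k$ the one to $2^{k-1}\le|\xi|<2^k$ for $k\ge1$. We write $U_k=P_kU$ and $U_{\le K}=P_{\le K}U=\sum_{k\le K}U_k$. In this section we use the norms
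\[
 \|f\|_{H^s}=\big\|2^{sk}\|f_k\|_2\big\|_{\ell^2_k},\qquad\|f\|_B=\textstyle\sum_k\|f_k\|_2.
\]

Recall that $H^{s_1}\cdot H^{s_2}\subset H^{s_1+s_2-3/2}$ if $s_1,s_2<3/2$ and $s_1+s_2>0$. In particular $H^1\cdot H^1\cdot H^{1+s}\subset H^s$ for $|s|\le1/4$. So for $\|U\|_2,\|U'\|_2\le M$ and $M\ge1$ we have
\begin{align}
 \|F(U)\|_{H^{-1/2}}&\lec M^3,\label{F1}\\
 \|F(U)-F(U')\|_{H^{-3/4}}+\|\cR(U)-\cR(U')\|_{H^{-1/4}}&\lec M^2\|U-U'\|_{H^{-1/4}},\label{F2}\\
 \|P_k\cR(U)\|_2&\lec M^2\textstyle\sum_j2^{-|k-j|/4}\|U_j\|_2,\label{F3}\\
 \|\cR(U)\|_{H^s}&\lec_sM^2\|U\|_{H^s}\quad(s\ge0).\label{F4}
\end{align}
For \eqref{F3}, decompose one factor and use $s=\pm1/4$. For \eqref{F4}, use the fractional Leibniz rule with three factors in $L^6$. For $s\ge1$, $F$ is Lipschitz on bounded sets of $H^s$. Thus $H^s$ data give a solution in $C_tH^s$, which exists as long as its $H^s$ norm stays bounded.

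\subsection{Bilinear estimates}
For a compact interval $I$ and $t_0\in I$, let
\EQ{\label{Y}
 \|V\|_{Y(I)}:=\|V\|_{L^\I(I;L^2)}+\|LV\|_{L^1(I;L^2)}\le\|V(t_0)\|_2+2\|LV\|_{L^1(I;L^2)}.}
This norm is increasing and subadditive with respect to $I$. We also set
\begin{align*}
 \|V\|_{Y^s}&=\big\|2^{sk}\|V_k\|_{Y}\big\|_{\ell^2_k},&\|V\|_Z&=\textstyle\sum_k\|V_k\|_Y,\\
 \|G\|_{N^s}&=\big\|2^{sk}\|G_k\|_{L^1L^2}\big\|_{\ell^2_k},&\|G\|_N&=\textstyle\sum_k\|G_k\|_{L^1L^2}.
\end{align*}
By the Minkowski and Cauchy-Schwarz inequalities,
\EQ{\label{CS}
 \|G\|_{N^s}\le\|G\|_{L^1H^s},\qquad\|V_{\le K}\|_Z\le\sqrt{K+1}\,\|V_{\le K}\|_{Y^0}.}

\begin{lem}\label{lem:bil}
Let $l=\max(j_1,j_2)$. Then
\[
 \|P_k\cB(V_{j_1},W_{j_2})\|_{L^1(I;L^2)}\lec|I|^{1/2}2^{-|k-l|/3}\|V_{j_1}\|_{Y(I)}\|W_{j_2}\|_{Y(I)},
\]
and the left side vanishes for $k>l+1$.
\end{lem}

\begin{proof}
The last claim follows from the Fourier supports. Let $v_1=e^{\pm itD}P_{j_1}f$ and $v_2=e^{\pm itD}P_{j_2}g$, with independent signs. We first show
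\EQ{\label{free}
 \|P_k(v_1v_2)\|_{L^2(\R^{1+3})}\lec2^{\min(j_1,j_2)}2^{-|k-l|/3}\|f\|_2\|g\|_2.}
We may assume $j_1\le j_2$. Klainerman and Tataru \cite{KT} (see also \cite{FK}) proved, for all signs and $0<\sigma<1/2$,
\[
 \|D^{-\sigma}(e^{\pm itD}f\,e^{\pm itD}g)\|_{L^2(\R^{1+3})}\lec\|f\|_{\dot H^{(1-\sigma)/2}}\|g\|_{\dot H^{(1-\sigma)/2}}.
\]
With $\sigma=1/3$ this gives \eqref{free} for $j_2\le j_1+2$. If $j_2\ge j_1+3$, then $|\xi|\sim2^{j_2}$ on the Fourier support of $v_1v_2$, and only $|k-l|\le1$ occurs. By Plancherel and Cauchy-Schwarz, $\|v_1v_2\|_{L^2}^2$ is at most $C\|f\|_2^2\|g\|_2^2$ times the supremum, over $\tau\in\R$ and $|\xi|\sim2^{j_2}$, of
\[
 \int_{|\eta|<2^{j_1},\,|\xi-\eta|<2^{j_2}}\de(\tau-|\eta|\mp|\xi-\eta|)\,d\eta.
\]
In the coordinates $\rho_1=|\eta|$, $\rho_2=|\xi-\eta|$ we have $d\eta=2\pi|\xi|^{-1}\rho_1\rho_2\,d\rho_1d\rho_2$, so this integral is $O(2^{2j_1})$. This proves \eqref{free}.

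An operator of order zero commutes with $P_j$, and maps $e^{itD}f$ to a sum of two free waves with opposite signs. The factor $\LR D^{-1}$ in $\cB$ cancels $2^{\min(j_1,j_2)}$. Hence for free waves, $P_k\cB(V_{j_1},W_{j_2})$ is bounded in $L^2_{t,x}$ with the constant $C2^{-|k-l|/3}$. In general we write, with $t_0=\min I$,
\[
 V(t)=e^{i(t-t_0)D}V(t_0)+\int_I1_{t'<t}\,e^{i(t-t')D}LV(t')\,dt',
\]
and likewise for $W$, and apply Minkowski's inequality. H\"older's inequality in $t$ gives the factor $|I|^{1/2}$.
\end{proof}

\begin{cor}
On any compact interval $I$,
\begin{align}
 \|\cB(V,W)\|_N&\lec|I|^{1/2}\|V\|_Z\|W\|_Z,\label{B1}\\
 \|\cB(V,V)\|_{N^s}&\lec_s|I|^{1/2}\|V\|_Z\|V\|_{Y^s}\quad(s\ge0),\label{B2}\\
 \|\cB(V,W)\|_{N^{-1/4}}+\|\cB(W,V)\|_{N^{-1/4}}&\lec|I|^{1/2}\|V\|_Z\|W\|_{Y^{-1/4}}.\label{B3}
\end{align}
\end{cor}

\begin{proof}
For $s>-1/3$, the sequence $2^{sj-|j|/3}1_{j\le1}$ is summable. By Lemma \ref{lem:bil} and Young's inequality, it suffices to bound the $\ell^1_l$ or $\ell^2_l$ norm of
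\[
 2^{sl}\|W_l\|_Y\sum_{j\le l}\|V_j\|_Y+2^{sl}\|V_l\|_Y\sum_{j\le l}\|W_j\|_Y.
\]
This is immediate for \eqref{B1} and \eqref{B2}. For \eqref{B3}, we use in the second term that $2^{-l/4}\sum_{j\le l}\|W_j\|_Y\lec\|W\|_{Y^{-1/4}}$.
\end{proof}

\subsection{Weak solutions on logarithmically short intervals}

\begin{lem}\label{lem:short}
For each $M\ge1$ there is $\de\in(0,1]$ with the following property. If $U$ is a weak solution of \eqref{abs} on $I_0$ and $\|U\|_{L^\I L^2}\le M$, then for all $K\ge0$ and $I\subset I_0$,
\[
 |I|\le\frac\de{K+1}\implies\|U_{\le K}\|_{Y^0(I)}\le2M.
\]
\end{lem}

\begin{proof}
The equation for $U_{\le K}$ involves all higher frequencies, for which no uniform bound is available at the start. We therefore begin with much shorter intervals, and enlarge them for all $K$ at once. For $\mu>0$ let
\[
 T_K=\min\Big(\frac\de{K+1},\ \mu2^{-K/2}\Big),\qquad
 \cA(\mu)=\sup_{K\ge0}\ \sup_{I\subset I_0,\ |I|\le T_K}\|U_{\le K}\|_{Y^0(I)}.
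\]
By \eqref{F1}, $\|P_{\le K}F(U)\|_2\lec2^{K/2}M^3$. So \eqref{Y} and \eqref{CS} give the first of the inequalities
\EQ{\label{start}
 \cA(\mu)\le M+CM^3\mu,\qquad\cA(2\mu)\le2\cA(\mu).}
The second follows by cutting intervals in half. We claim that
\EQ{\label{boot}
 \cA(\mu)\le M+C\de M^3+C\de^{1/2}\cA(\mu)^2,}
with $C$ independent of $\mu$, $\de$ and $M$.

Let $|I|\le T_K$, and decompose
\EQ{\label{dec}
 &\cB(U,U)=\cB(U_{\le K},U_{\le K})+\sum_{l>K}\cB^l,\\
 &\cB^l:=\cB(U_{\le l},U_{\le l})-\cB(U_{\le l-1},U_{\le l-1}).}
The series converges in $H^{-1/2}$ for each $t$. By \eqref{F4}, \eqref{B2} and \eqref{CS},
\[
 \|\cR(U)\|_{N^0(I)}\lec\de M^3,\qquad\|\cB(U_{\le K},U_{\le K})\|_{N^0(I)}\lec\de^{1/2}\cA(\mu)^2.
\]
Suppose that $I$ is divided into $\nu$ equal intervals, on each of which $\|U_{\le l}\|_{Y^0}\le A$. Applying Lemma \ref{lem:bil} and \eqref{CS} on each of them, we get
\EQ{\label{tail}
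 \|P_k\cB^l\|_{L^1(I;L^2)}\lec2^{-|k-l|/3}\big(\nu(l+1)|I|\big)^{1/2}A^2.}
For $l>K$ we have $(l+1)/(K+1)\le1+l-K$. Hence we can take $A=\cA(\mu)$ and $\nu=\lceil T_K/T_l\rceil\lec2^{(l-K)/2}$, and moreover $(l+1)|I|\le\de(1+l-K)$. Thus for $k\le K$,
\begin{align*}
 \sum_{l>K}\|P_k\cB^l\|_{L^1(I;L^2)}&\lec\de^{1/2}\cA(\mu)^2\sum_{l>K}2^{-(l-k)/3}2^{(l-K)/4}(1+l-K)^{1/2}\\
 &\lec\de^{1/2}\cA(\mu)^22^{-(K-k)/3}.
\end{align*}
This is square summable over $k\le K$, and \eqref{boot} follows from \eqref{Y}.

Take $\de=cM^{-2}$ with a small constant $c$. Then by \eqref{boot}, $\cA(\mu)\le4M$ implies $\cA(\mu)\le2M$. By \eqref{start}, we have $\cA(\mu)\le2M$ for small $\mu$, and this bound passes from $\mu$ to $2\mu$. Letting $\mu\to\I$ proves the lemma.
\end{proof}

\subsection{Uniqueness and regularity}

\begin{lem}\label{lem:diff}
For each $M\ge1$ there are $\tau,C_M>0$ such that any two weak solutions of \eqref{abs} on $I_0$, bounded by $M$ in $L^2$, satisfy
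\[
 \|U(t)-U'(t)\|_{H^{-1/4}}\le C_M\|U(t_0)-U'(t_0)\|_{H^{-1/4}}^{1/2}
\]
for all $t,t_0\in I_0$ with $|t-t_0|\le\tau$.
\end{lem}

\begin{proof}
Fix $K$ and let $W=U_{\le K}-U'_{\le K}$. With the notation of \eqref{dec},
\[
 LW=P_{\le K}\Big[\cB(U_{\le K},W)+\cB(W,U'_{\le K})+\cR(U)-\cR(U')+\sum_{l>K}(\cB^l-{\cB'}^l)\Big].
\]
Let $|I|\le\de'/(K+1)$ with $0<\de'\le\de$. We estimate the right side in $N^{-1/4}(I)$, with constants depending only on $M$. By \eqref{B3}, \eqref{CS} and Lemma \ref{lem:short}, the first two terms are $O(\sqrt{\de'}\|W\|_{Y^{-1/4}})$. By \eqref{F2}, $\cR(U)-\cR(U')$ is $O(\de'\|W\|_{Y^{-1/4}}+2^{-K/4})$. For the last sum, Lemma \ref{lem:short} allows us to use \eqref{tail} with $\nu=1+l-K$ and $A=2M$. This gives the bound
\[
 \sum_{l>K}\sum_{k\le K}2^{-k/4}2^{-(l-k)/3}(1+l-K)\lec2^{-K/4}.
\]
We fix $\de'$ small, depending only on $M$. As $\|W\|_{Y^{-1/4}(I)}$ is finite, \eqref{Y} yields, for any $t_1\in I$,
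\[
 \|W\|_{L^\I(I;H^{-1/4})}\le\|W\|_{Y^{-1/4}(I)}\le2\|W(t_1)\|_{H^{-1/4}}+C2^{-K/4}.
\]
An interval of length at most $\tau:=\de'/8$ is the union of at most $K/8+2$ such intervals. Therefore, with $d_0=\|U(t_0)-U'(t_0)\|_{H^{-1/4}}\le2M$,
\[
 \|U(t)-U'(t)\|_{H^{-1/4}}\lec2^{K/8}(d_0+2^{-K/4})
\]
for every $K\ge0$. Choose $2^{-K/4}\sim d_0/(2M)$, or let $K\to\I$ if $d_0=0$.
\end{proof}

\begin{lem}\label{lem:reg}
Let $s\ge1$, $M\ge1$, and let $U\in C(I_0;H^s)$ solve \eqref{abs} with $\|U\|_{L^\I L^2}\le M$. If $t_0\in I\subset I_0$ and $|I|\le c_s(M+\|U(t_0)\|_B)^{-2}$, then
\EQ{\label{besov}
 \|U\|_{Z(I)}\le2\|U(t_0)\|_B,\qquad\|U\|_{Y^s(I)}\le2\|U(t_0)\|_{H^s}.}
Moreover, $\|U(t)\|_{H^s}$ is bounded on every bounded subset of $I_0$.
\end{lem}

\begin{proof}
Since $LU\in C(I_0;H^s)$, both norms in \eqref{besov} are finite and continuous in the endpoints of $I$. By \eqref{Y}, \eqref{F3}, \eqref{F4}, \eqref{B1} and \eqref{B2},
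\begin{align*}
 \|U\|_Z&\le\|U(t_0)\|_B+C(|I|^{1/2}\|U\|_Z+|I|M^2)\|U\|_Z,\\
 \|U\|_{Y^s}&\le\|U(t_0)\|_{H^s}+C_s(|I|^{1/2}\|U\|_Z+|I|M^2)\|U\|_{Y^s}.
\end{align*}
So \eqref{besov} follows by a continuity argument. If $\|U(t_0)\|_{H^s}\le2^K$, then
\[
 \|U(t_0)\|_B\le\sqrt{K+1}\,M+2^{-K}\|U(t_0)\|_{H^1}\le2M\sqrt{K+1}.
\]
Hence $\|U(t)\|_{H^s}\le2^{K+1}$ for $|t-t_0|\le c_s/(9M^2(K+1))$. The sum of these lengths over $K$ diverges, which proves the last claim.
\end{proof}

Lemma \ref{lem:diff} gives the uniqueness of weak solutions. If a weak solution has $H^s$ data, it therefore agrees with the $H^s$ solution as long as both exist, and by Lemma \ref{lem:reg} the latter cannot break down first. This proves Theorem \ref{thm:gen} (a), and the uniqueness and regularity in Theorem \ref{thm:wp}.

\subsection{Existence and continuous dependence}
Both $E$ and \eqref{genE} can be written as $\cE(U)=\frac12\|U\|_2^2+G(U)$, where
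\EQ{\label{Glip}
 |G(U)-G(U')|\le C_M\|U-U'\|_{H^{-1/4}}\qquad(\|U\|_2,\|U'\|_2\le M).}
For $E$, this follows from $H^1\cdot H^1\subset H^{1/4}$ and $H^{3/4}\subset L^4$. For \eqref{genE}, after an integration by parts, the variation of $G$ is the pairing of the variation of $\Phi$, measured in $H^{3/4}\subset L^2\cap L^4$, with a function bounded in $L^2+L^{4/3}$.

Let $\|U(0)\|_2\le M$, and let $U^j$ be the $H^\I$ solution with the data $P_{\le j}U(0)$. As long as $\|U^j\|_2\le M+1$, \eqref{F1} gives $\|U^j(t)-U^j(0)\|_{H^{-1}}\lec_M|t|$. By interpolation, \eqref{Glip} and the conservation of $\cE$,
\[
 \|U^j(t)\|_2^2\le M^2+C_M|t|^{1/4}.
\]
By Lemma \ref{lem:reg}, all $U^j$ therefore exist and are bounded by $M+1$ on an interval $[-T,T]$ with $T=T(M)$. By Lemma \ref{lem:diff} they converge in $C([-T,T];H^{-1/4})$, and by \eqref{F2} the limit $U$ is a weak solution. The weak lower semicontinuity of the norm and \eqref{Glip} give $\cE(U(t))\le\cE(U(0))$.

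We may start the same construction at any time $t_0$, and by uniqueness it reproduces $U$. So $\cE(U(t))\le\cE(U(t_0))$ whenever $|t-t_0|\le T(M+1)$. Exchanging $t$ and $t_0$, we see that $\cE$ is conserved. Then $\|U(t)\|_2$ is continuous by \eqref{Glip}, and so $U\in C([-T,T];L^2)$.

If a sequence of solutions satisfies $U^j(0)\to U(0)$ in $L^2$, and $t_j\to t$, then $U^j(t_j)\to U(t)$ in $H^{-1/4}$ by Lemma \ref{lem:diff}. The $L^2$ norms converge by the conservation of $\cE$ and \eqref{Glip}. Thus $U^j\to U$ in $C([-T,T];L^2)$.

Since $T$ depends only on $M$, a maximal solution can end at a finite time only if $\|U(t)\|_2\to\I$. Under the last assumption of Theorem \ref{thm:gen}, we have $\|\na_{t,x}\Phi\|_2^2\le4\cE+C\|\Phi\|_2^2$, and Gronwall's inequality excludes this. The proof of Theorem \ref{thm:gen} is complete.

\subsection{Failure of uniform continuity}
We prove the last statement of Theorem \ref{thm:wp}. Fix $0<\e\ll T\ll1$, and write $\xi=(\xi_1,\xi')$. For large $K$ let
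\[
 \hat f=\frac1K\sum_{k=K+1}^{2K}2^{-k}1_{\Omega_k},\qquad
 \Omega_k=\{2^{k-1}\le-\xi_1\le\tfrac342^k,\ |\xi'|\le2^{k/2}\}.
\]
Then $\|f\|_B\sim1$ and $\|f\|_2\sim K^{-1/2}$. On $\Omega_k$ we have $0\le|\xi|+\xi_1\le1$. Hence the bounded and uniformly continuous function $u^0=\e\LR D^{-1}\operatorname{Re}e^{itD}f$ satisfies $u^0(t,te_1)\ge2c\e$ on $[0,T]$, with $c>0$ independent of $K$. Choose $g$ with $\hat g\in C_0^\I$ and $\|g\|_2=1$, so concentrated at the origin that
\[
 \int u^0(t,x)|g(x-te_1)|^2dx\ge c\e\qquad(0\le t\le T).
\]
Let $U$ solve \eqref{KGZ1} with $U(0)=(i\e f,\e e^{-i\la x_1}g)$, where $\la$ is large depending on $K$ and $g$. Let $U^0=e^{itD}U(0)$, and let $(u^0,n^0)$ be the corresponding pair of real functions.

We have $\|U(0)\|_B\lec\e$, so $\|U\|_{Z([0,T])}\lec\e$ by \eqref{besov}. The linear term of $F$ is $i(\LR D-D)\cU$. Thus \eqref{Y} and \eqref{B1} give
\[
 \|U-U^0\|_Z\lec T\|U-U^0\|_Z+2^{-K}+\e^2,
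\]
and then $\|nu-n^0u^0\|_{L^1L^2}\lec\e^3+2^{-K}$.

Put $h(t)=e^{it\LR D}(e^{-i\la x_1}g)$. As $\la\to\I$, we have in $C([0,T];L^2)$
\[
 h=e^{i\la(t-x_1)}g(x-te_1)+o(1),\qquad n^0=\e(h+\bar h)/\sqrt2+o(1).
\]
We pair the equation of $\cU$ with $h$. The term $\int u^0\bar h^2dx$ tends to $0$ by the Riemann-Lebesgue lemma, and so
\[
 \|\cU(T)\|_2\ge\tfrac c2T\e^2-C\e^3-CK^{-1/2}\ge\tfrac c4T\e^2
\]
for large $K$ and $\la$. The solution with the data $(0,\e e^{-i\la x_1}g)$ has $\cU\equiv0$. Both data have norm $O(\e)$, and their distance is $O(K^{-1/2})$. This finishes the proof of Theorem \ref{thm:wp}.

\section{Global existence and blow up in finite time}
By Lemma \ref{lem:var} (a) and the conservation of energy, $\K^+$ and $\K^-$ are invariant under the flow.

\subsection{Global existence and a bound on light cones}
On $\K^+$ we have $\|X\|^2\le6E$ by \eqref{well2}, so these solutions are global. The variational structure also controls them on light cones, with no symmetry assumption.

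\begin{lem}\label{lem:cone}
For any solution in $\K^+$, both signs and almost every $s\in\R$,
\[
 \int_{\R^3}(1+|x|^{-2})\,u(s\pm|x|,x)^2dx\le16J_0.
\]
\end{lem}

\begin{proof}
First let the solution be regular. For $|\te|<1$, the function $u_\te(x)=u(s+\te|x|,x)$ has compact support, and it is continuous in $\te$ with values in $H^1$. Integrating \eqref{locE} between $t=s$ and $t=s+\te|x|$, we get
\[
 E=\int_{\R^3}\big[{\bf e}+\te(\dot u\,\p_ru+\tfrac12\dot\phi\,\p_r\phi)\big](s+\te|x|,x)\,dx\ge J(u_\te).
\]
Here we used $\dot u^2+|\na u|^2+2\te\dot u\p_ru=|\na u_\te|^2+(1-\te^2)\dot u^2$, and the same identity for $\phi$. By \eqref{well1}, $\|u_\te\|_{H^1}^2$ never equals $4J_0$. It is less than $4J_0$ at $\te=0$, and hence for all $|\te|<1$. Hardy's inequality and Fatou's lemma as $\te\to\pm1$ give the claim.

A general solution in $\K^+$ is a limit of regular ones in $C_{loc}(\R;\cH)$. Along a subsequence $u$ converges almost everywhere in $\R^{1+3}$, and we apply Fatou's lemma again.
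\end{proof}

\subsection{Blow up}
We prove Theorem \ref{thm:dich} (b), using the auxiliary function of \cite[Section 3]{GNW2}. Suppose that a solution in $\K^-$ exists for all $t\ge0$. Let $n_*$ be the projection of $n(0)$ to the frequencies $|\xi|<\e$. Then $n-n_*\in C^1_t\dot H^{-1}$, and
\[
 z(t)=\|u\|_2^2+\tfrac12\|D^{-1}(n-n_*)\|_2^2
\]
is of class $C^2$. Put $\rho=\|u\|_{H^1}^2+\frac12\|n\|_2^2$ and $\omega=\|\dot u\|_2^2+\frac12\|D^{-1}\dot n\|_2^2$. The equations and $\Ga=\rho+\omega-2E$ give
\begin{align*}
 z''&=2\omega-2\rho+3\Ga+\LR{n_*,n-u^2}\\
 &=5\omega+\rho-6E+\LR{n_*,n-u^2}.
\end{align*}
Since $(u,0,n,0)\in\K^-$, Lemma \ref{lem:var} (a) shows $\rho\ge6J_0$. Hence
\[
 \rho-6E\ge\big(1-\max(E,0)/J_0\big)\rho,\qquad|\LR{n_*,n-u^2}|\lec\|n_*\|_2\,\rho.
\]
For small $\e$ we obtain $z''\ge5\omega+c$ with $c>0$. So $z\to\I$. As $(z')^2\le4z\omega$, we also have $zz''\ge\frac54(z')^2$. Thus $z^{-1/4}$ is positive and concave on $[0,\I)$ and tends to $0$, which is impossible. Negative times are treated by time reversal.

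\section{Scattering in the radial case}
Here we finish the proof of Theorem \ref{thm:dich} (a).

\begin{lem}\label{lem:mor}
Every radial solution in $\K^+$ with $E<\te J_0$, $0<\te<1$, satisfies
\[
 \int_\R\int_{\R^3}\LR x^{-2}\big(|\na u|^2+|x|^{-2}u^2\big)dx\,dt\le C(\te).
\]
\end{lem}

\begin{proof}
By approximation we may assume that the solution is regular. Lemma \ref{lem:var} (b), applied to $(\chi_Ru,\chi_Rn)$, gives $2\int\chi_R^3nu^2dx\le\ka\cD_R$. We also have
\[
 \Big|\chi_R^2+\frac ar-2\chi_R^3\Big|\lec\min\Big(\frac rR,\frac Rr\Big)\lec\sum_{j\ge0}4^{-j}\frac rR1_{r\le2^jR}.
\]
By the radial Sobolev inequality $\||x|^{1/2}f\|_\I\lec\|\na f\|_2$, for any $R'\ge1$,
\[
 \int_{|x|\le R'}|x||n|u^2dx\lec\sqrt{R'}\,\|\chi_{R'}n\|_2\,\||x|^{1/2}\chi_{R'}u\|_\I\|u\|_2\lec\sqrt{R'}\,\cD_{R'}.
\]
Thus \eqref{virial} implies
\EQ{\label{vir2}
 (1-\ka)\cD_R\le\cM_R'+CR^{-1/2}\sum_{j\ge0}2^{-3j/2}\cD_{2^jR}.}
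For $T>0$ and $R_0\ge1$, let $\Lambda=\sup_{R\ge R_0}R^{-1}\int_{-T}^T\cD_Rdt$. It is finite, because $\cD_R\lec1$. Integrating \eqref{vir2} and using $|\cM_R|\lec R$, we get
\[
 (1-\ka)\Lambda\le C+CR_0^{-1/2}\Lambda.
\]
We fix a large $R_0=R_0(\te)$ and let $T\to\I$. Then $\int_\R\cD_Rdt\le C(\te)R$ for all $R\ge R_0$. By Hardy's inequality,
\[
 \int_{|x|\le R}(|\na u|^2+|x|^{-2}u^2)dx\lec\cD_R.
\]
Summation over $R=2^jR_0$ with the weights $4^{-j}$ gives the lemma.
\end{proof}

Now let $X$ be a radial solution in $\K^+$. We extend $u,n,\phi$ as even functions of $r\in\R$, so that $m$ is odd and $p$ is even.

{\bf Step 1:} The wave component.

Let $\zeta=m+p$. Then $2\pi\|\zeta\|_{L^2(\R)}^2=\|n\|_2^2+\|D^{-1}\dot n\|_2^2$, and the free wave flow acts on $\zeta$ by translation. By \eqref{1d}, $(\p_t+\p_r)\zeta=\Theta:=u(u+2ru_r)$, that is,
\EQ{\label{transport}
 \zeta(t,t-s)=\zeta(0,-s)+\int_0^t\Theta(t',t'-s)\,dt'.}
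This extends from regular solutions to all radial ones, since $u\mapsto\Theta$ is continuous from $H^1(\R^3)$ to $L^1(\R)$ by Hardy's inequality. The line $t=s+r$, $r\in\R$, represents the two cones $t=s\pm|x|$. So Lemma \ref{lem:cone} says that
\EQ{\label{line}
 \int_\R\LR r^2u(s+r,r)^2dr\lec1\qquad\text{for a.e. }s.}
Let $\gamma(s)=\int_\R|\Theta(s+r,r)|dr$. By Cauchy-Schwarz, \eqref{line} and Lemma \ref{lem:mor},
\[
 \|\gamma\|_{L^2(\R)}^2\lec\iint_{\R^2}\LR r^{-2}(u^2+r^2u_r^2)\,dr\,dt<\I.
\]
By dominated convergence, \eqref{transport} converges in $L^2_s$ as $t\to\pm\I$. This is the scattering of $(n,\dot n)$.

{\bf Step 2:} A weighted bound on the nonlinearity.

By \eqref{transport}, $|\zeta(t,r)|\le\beta(t-r)$ with $\beta(s)=|\zeta(0,-s)|+\gamma(s)\in L^2$. Since $m$ is the odd part of $\zeta$, \eqref{line} yields
\EQ{\label{nu}
 \|\LR xnu\|_{L^2(\R^{1+3})}^2&=2\pi\iint_{\R^2}\LR r^2u^2m^2\,dr\,dt\\
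 &\lec\iint_{\R^2}\LR r^2u^2\beta(t-r)^2\,dr\,dt\lec\|\beta\|_2^2.}

{\bf Step 3:} The Klein-Gordon component.

We use the Kato smoothing estimate
\EQ{\label{kato}
 \|\LR x^{-1}e^{it\LR D}h\|_{L^2(\R^{1+3})}\lec\|h\|_2.}
For radial $h$ it has a short proof. Write $rh=\int_0^\I\sin(r\rho)b(\rho)d\rho$, so that $\|h\|_2\sim\|b\|_{L^2(0,\I)}$. By Plancherel's theorem in $t$, the square of the left side of \eqref{kato} is a constant times
\[
 \int_0^\I\frac{\LR\rho}\rho|b(\rho)|^2\int_0^\I\frac{\sin^2(r\rho)}{1+r^2}dr\,d\rho,
\]
and the inner integral equals $\frac\pi4(1-e^{-2\rho})\lec\rho/\LR\rho$.

By \eqref{KGZ1} and the dual of \eqref{kato},
\[
 \|e^{-it_2\LR D}\cU(t_2)-e^{-it_1\LR D}\cU(t_1)\|_2\lec\|\LR xnu\|_{L^2([t_1,t_2]\times\R^3)}.
\]
By \eqref{nu}, this tends to $0$ as $t_1,t_2\to\pm\I$. The proof of Theorem \ref{thm:dich} is complete.

\section{The dynamics without symmetry}
This section is devoted to Theorem \ref{thm:nonrad}. Write $x=(x_1,x')$. We have $E-\cP=q-\Ga/2$, where $q=\frac12\|\cdot\|^2-\cP$ is the nonnegative quadratic form
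\[
 q(X)=\frac12\int\big[(\dot u+\p_1u)^2+|\na'u|^2+u^2\big]dx+\frac14\int\big[(n-\p_1\phi)^2+|\na'\phi|^2\big]dx.
\]
It is invariant under $S(t)$ and weakly lower semicontinuous. It is so degenerate that the cubic term can dominate it near the origin.

\begin{lem}\label{lem:small}
There are $X^\flat\in\cH$ of arbitrarily small norm with $E(X^\flat)<\cP(X^\flat)$.
\end{lem}

\begin{proof}
For $f,g\in C_0^\I$, let $u=\e f(x_1/\e,x')$, $\phi=\e g(x_1/\e,x')$, $\dot u=-\p_1u$ and $n=\p_1\phi$. Then $\|X^\flat\|^2=O(\e)$, and
\[
 (E-\cP)(X^\flat)=\e^3\int\big[\tfrac12(|\na'f|^2+f^2)+\tfrac14|\na'g|^2-\tfrac12f^2\p_1g\big]dx.
\]
To make this negative, take a pair with $\int f^2\p_1g>0$ and multiply it by a large constant. Then let $\e\to0$.
\end{proof}

We also need a splitting property. If $X^j\rightharpoonup X$ in $\cH$, then
\EQ{\label{split}
 \mathcal F(X^j)=\mathcal F(X)+\mathcal F(X^j-X)+o(1)\qquad\text{for }\mathcal F=\|\cdot\|^2,\ \cP,\ E.}
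This is clear for the quadratic terms. The cross terms in $\Ga$ tend to $0$ because $n^j-n\rightharpoonup0$ and, by Rellich's theorem, $u(u^j-u)\to0$ and $(u^j-u)^2\rightharpoonup0$ in $L^2$.

\subsection{The scattering data are nowhere dense}

\begin{lem}\label{lem:weak}
For each $X_0\in\K^+$, $S(-t)X(t)$ has a weak limit $X_+$ as $t\to\I$. If $X_0^j\rightharpoonup X_0$ with $X_0^j,X_0\in\K^+$, then $X_+^j\rightharpoonup X_+$.
\end{lem}

\begin{proof}
Let $\hat h\in C_0^\I(\R^3\setminus\{0\})$. By stationary phase, for $t\ge1$,
\[
 |e^{it\LR D}h|\lec t^{-3/2},\qquad|De^{itD}h|\lec t^{-1}\LR{t-|x|}^{-2}.
\]
Using \eqref{KGZ1}, the bound $\|nu\|_1\lec1$ and Lemma \ref{lem:cone}, we obtain for $T\ge1$
\[
 \int_T^\I\Big(\big|\p_t\LR{\cU,e^{it\LR D}h}\big|+\big|\p_t\LR{\cN,e^{itD}h}\big|\Big)dt\le C_hT^{-1/2},
\]
uniformly for $X_0\in\K^+$. Such $h$ are dense in $L^2$, and $\K^+$ is bounded. Hence the pairing of $S(-t)X(t)$ with any fixed element of $\cH$ converges, uniformly on $\K^+$.

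It remains to show that $X^j(t)\rightharpoonup X(t)$ for each $t$. The corresponding $U^j$ are bounded in $L^2$ and uniformly Lipschitz in $H^{-1}$. So every subsequence has a further subsequence which converges weakly for all $t$. Along it $u^j(t)$ converges in $L^4_{loc}$, so the limit is a weak solution with the data $X_0$. By Theorem \ref{thm:wp} it is equal to $X$.
\end{proof}

For $X_0\in\K^+$ define the defect
\[
 \mathfrak d(X_0)=(E-\cP)(X_0)-q(X_+).
\]
By Lemma \ref{lem:weak} it is upper semicontinuous, so $\cO=\{\mathfrak d<0\}$ is open.

Suppose that the solution with the data $X_0\in\K^+$ scatters. Then $\|u(t)\|_4\to0$, as this holds for free Klein-Gordon waves of finite energy. The conservation of $E-\cP$ gives $\mathfrak d(X_0)=0$, so $X_0\notin\cO$. Now take a sufficiently small $X^\flat$ from Lemma \ref{lem:small}, and let
\[
 X_0^j=X_0+X^\flat(\cdot-je_1)\rightharpoonup X_0.
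\]
By \eqref{split} and Lemma \ref{lem:var} (a), $X_0^j\in\K^+$ for large $j$. By \eqref{split} and Lemma \ref{lem:weak},
\[
 \limsup_{j\to\I}\mathfrak d(X_0^j)\le\mathfrak d(X_0)+(E-\cP)(X^\flat)<0.
\]
Since $\|X_0^j-X_0\|=\|X^\flat\|$ is arbitrarily small, $X_0$ lies on the boundary of $\cO$. The boundary of an open set is nowhere dense, and Theorem \ref{thm:nonrad} (a) follows.

\subsection{Stable travelling waves}
Fix $0<E_0<J_0$ and let
\[
 \sigma=\sup\{\cP(X)/E(X)\mid X\in\K^+,\ 0<E(X)\le E_0\}.
\]
By Lemma \ref{lem:small} and \eqref{well2}, $1<\sigma\le3$. Let $\cG$ be the set of maximizers.

{\bf Step 1:} The maximizers are travelling waves of energy $E_0$.

For $X\in\cG$ we have $\Ga\ge2(\cP-E)>0$. Hence
\[
 \frac{\cP(\la X)}{E(\la X)}=\frac{2\cP(X)}{\|X\|^2-\la\Ga(X)}
\]
is strictly increasing near $\la=1$. This forces $E(X)=E_0$, so $X$ is a local maximizer of $\cP$ on $\{E=E_0\}$. By \eqref{Gbd},
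\[
 E'(X)X=\|X\|^2-\tfrac32\Ga=2E_0-\tfrac12\Ga>0.
\]
Since $\cP'(X)X=2\sigma E_0$, the Lagrange multiplier rule gives $E'(X)=c\cP'(X)$ with $c=(2E_0-\Ga/2)/(2\sigma E_0)\in(0,1)$. In the variables $(u,\dot u,n,\phi)$ this reads
\begin{align*}
 \dot u&=-c\p_1u,&\De u-u+nu&=-c\p_1\dot u,\\
 u^2-n&=-c\p_1\phi,&-\De\phi&=-c\p_1n.
\end{align*}
In view of \eqref{nphi}, $X(x-cte_1)$ solves \eqref{KGZ}.

{\bf Step 2:} Compactness.

Let $0\ne X^j\in\K^+$ satisfy
\EQ{\label{maxseq}
 \limsup_{j\to\I}E(X^j)\le E_0,\qquad\cP(X^j)/E(X^j)\to\sigma.}
We claim that after translations a subsequence converges to an element of $\cG$. For large $j$,
\[
 \|X^j\|^2\lec E(X^j)\lec(\cP-E)(X^j)\le\tfrac12\Ga(X^j)\lec\|X^j\|^2\|u^j\|_4.
\]
So $\|u^j\|_4$ is bounded below, while $u^j$ is bounded in $H^1$. By Lions' lemma \cite{Li}, after translations and along a subsequence, $X^j\rightharpoonup X\ne0$. Put $\tilde X^j=X^j-X$. By \eqref{split},
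\[
 \|X\|^2+\|\tilde X^j\|^2\le6E_0+o(1),\qquad E(X)+E(\tilde X^j)\le E_0+o(1).
\]
By \eqref{well2}, $E(X)>0$ and $E(\tilde X^j)\ge\|\tilde X^j\|^2/6$ for large $j$. Thus both $X$ and $\tilde X^j$ lie in $\K^+\cap\{E\le E_0\}$, where $\sigma E-\cP\ge0$. Since $(\sigma E-\cP)(X^j)\to0$, \eqref{split} shows that $X\in\cG$. By Step 1, $E(X)=E_0$, and hence $\tilde X^j\to0$. This proves the claim. In particular, $\cG$ is nonempty and compact modulo translations.

{\bf Step 3:} Stability.

Let $\dist(X^j(0),\cG)\to0$, and let $t_j\in\R$ be arbitrary. For large $j$ the solutions are in $\K^+$. By the conservation of $E$ and $\cP$, the sequence $X^j(t_j)$ satisfies \eqref{maxseq}. Step 2 gives $\dist(X^j(t_j),\cG)\to0$. This completes the proof of Theorem \ref{thm:nonrad}.

\end{document}
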